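\documentclass[10pt]{elsarticle}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{\noindent\setcounter{equation}{0}{\it Proof. }}{\hfill$\Box$\vspace{2ex}}
\def\longbox#1{\parbox{0.85\textwidth}{#1}}

\begin{document}

\begin{frontmatter}
\title{$4$-coloring $(P_6+rP_2)$-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For every fixed $r$ we give a polynomial-time algorithm that decides whether a graph with no induced $P_6+rP_2$ is $4$-colorable, even when some vertices are precolored. We also prove that $4$-coloring is NP-complete for $(P_6+P_3)$-free graphs. This determines the complexity of $4$-coloring $H$-free graphs for every graph $H$ that contains an induced $P_6$. The case $r=0$ is a new and much shorter proof of the theorem of Chudnovsky, Spirkl and Zhong on $P_6$-free graphs.
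\end{abstract}
\end{frontmatter}

\section{Introduction}

A \emph{$k$-coloring} of a graph assigns a color from $\{1,\ldots,k\}$ to each vertex so that the ends of every edge get different colors. The \emph{$k$-coloring problem} asks whether one exists. In the \emph{$k$-precoloring extension problem} the colors of some vertices are prescribed.

A graph \emph{contains} $H$ if it has an induced subgraph isomorphic to $H$, and is \emph{$H$-free} otherwise. We write $P_\ell$ for the path on $\ell$ vertices, $H+H'$ for a disjoint union, and $rH$ for the union of $r$ disjoint copies of $H$. A central question in algorithmic graph coloring is: {\it For which graphs $H$ can $H$-free graphs be $k$-colored in polynomial time?} The main results for $k\ge4$ are as follows (see \cite{Rz} for a recent account).
\begin{itemize}
\itemsep=0em
\item The problem is NP-complete unless $H$ is a disjoint union of paths \cite{EHK,Holyer,LG}.
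\item It is polynomial for every $k$ if $H=P_5+rP_1$ \cite{HKLSS,CGKP} or $H=rP_3$ \cite{HLS,CHS}.
\item It is NP-complete if $H=P_7$ \cite{Huang}, if $k\ge5$ and $H$ is $P_6$ \cite{Huang} or $P_5+P_2$ \cite{CHSZ}, and if $k\ge6$ and $H=P_4+P_2$ \cite{Rz}.
\item For $k=4$ and $H=P_6$, several subclasses were solved first, among them the $(P_6,\mbox{bull})$-free graphs by Maffray and Pastor \cite{MP}. Then Chudnovsky, Spirkl and Zhong \cite{CSZ} solved $4$-precoloring extension for all $P_6$-free graphs, in two long papers.
\end{itemize}
We find exactly how far beyond $P_6$ one can go with four colors.

\begin{theorem}\label{thm:main}
For every fixed $r\ge0$, there is a polynomial-time algorithm that solves $4$-precoloring extension for $(P_6+rP_2)$-free graphs, and finds an extension when one exists.
\end{theorem}

\begin{theorem}\label{thm:hard}
The $4$-coloring problem is NP-complete for $H$-free graphs when $H$ is any of $P_6+P_3$, $P_5+P_4$ and $P_5+P_3+P_2$.
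\end{theorem}

A disjoint union of paths that contains $P_6$, but neither $P_7$ nor $P_6+P_3$, is contained in some $P_6+rP_2$. So these theorems and the results listed above give a dichotomy.

\begin{theorem}\label{thm:dich}
Let $H$ be a graph that contains $P_6$. For $H$-free graphs, $4$-coloring and $4$-precoloring extension are polynomial if $H$ is contained in $P_6+rP_2$ for some $r$, and are NP-complete otherwise.
\end{theorem}

Our proof of Theorem~\ref{thm:main} does not use the results of \cite{CSZ}, but several of its ideas come from earlier work. The combination of linear programming duality and VC-dimension in Section~\ref{sec:tower} is adapted from Bousquet, Lagoutte and Thomass\'e \cite{BLT}. Shrinking lists to destroy a configuration that has no large packing is a step in \cite{HLS}. We use modules and magnets as in \cite{MP}. Splitting the colors into two pairs and finishing with $2$-satisfiability also occurs in \cite{CSZ}. Our hardness proof, like those in \cite{GPS,Huang}, destroys long induced paths by joining vertices with disjoint lists.

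In Section~\ref{sec:tower} we reduce the problem to graphs equipped with a nested sequence of list assignments, called a tower. In Section~\ref{sec:red} we simplify a tower by four reduction rules. In Section~\ref{sec:free} we solve what remains, which proves Theorem~\ref{thm:main}. Section~\ref{sec:hard} proves Theorem~\ref{thm:hard}.

\medskip

For a set $S$ of vertices, $N(S)$ is the set of vertices outside $S$ with a neighbor in $S$, and $N[S]=S\cup N(S)$. Two disjoint sets are \emph{complete} (\emph{anticomplete}) to each other if all (none) of the edges between them are present. A vertex outside $S$ is \emph{mixed} on $S$ if it is neither complete nor anticomplete to $S$.

\subsection{Lists and modules}

A \emph{list assignment} $L$ gives each vertex $v$ a set $L(v)\subseteq\{1,2,3,4\}$. An \emph{$L$-coloring} is a $4$-coloring in which each vertex takes a color from its list. We write $123$ for $\{1,2,3\}$, and so on. A \emph{pair} is a set $\pi$ of two colors, and $\bar\pi$ is the complementary pair. Two pairs \emph{cross} if they share exactly one color.

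A set of vertices is \emph{homogeneous} if no vertex is mixed on it. A \emph{module} of $G$ is a maximal homogeneous set different from $V(G)$. We use the following results.
\begin{itemize}
\itemsep=0em
\item If all lists have size at most two, then an $L$-coloring, if there is one, can be found in polynomial time by $2$-satisfiability \cite{APT}.
\item The same is true, for fixed $r$, if the graph is $(P_6+rP_3)$-free and all lists lie in a common set of three colors \cite{CHSZ}. Hence in a $(P_6+rP_2)$-free graph we can search in polynomial time for an $L$-coloring that uses at most three colors.
\item If $G$ has at least two vertices and both $G$ and its complement are connected, then the modules partition $V(G)$ \cite{Gallai}, and they can be found in polynomial time.
\end{itemize}

\section{Towers}\label{sec:tower}

Let $T=600$. A \emph{tower} of $G$ is a sequence of list assignments $L_0,\ldots,L_T$, with $L_0(v)\subseteq\cdots\subseteq L_T(v)$ for every vertex $v$, that has the following properties.
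\begin{itemize}
\itemsep=0em
\item[(T1)] Some vertex $v$ has $|L_T(v)|<4$.
\item[(T2)] For each color $i$, the vertices $v$ with $i\in L_T(v)$ induce a $P_6$-free graph.
\item[(T3)] If $s<T$ and $u$-$v$-$w$ is an induced path such that $L_s(u)$, $L_s(v)$, $L_s(w)$ pairwise intersect, then $L_s(v)\cap L_s(w)\subseteq L_{s+1}(u)$.
\end{itemize}
These properties can be tested in polynomial time. They remain true if we shrink the lists of $L_0$.

\begin{theorem}\label{thm:tower}
For fixed $r$, given a connected $(P_6+rP_2)$-free graph $G$ with at least two vertices, one can compute in polynomial time a set of towers such that every $4$-coloring of $G$ is an $L_0$-coloring for one of them.
\end{theorem}

For the rest of this section we fix such a graph $G$ and a $4$-coloring $\varphi$ of $G$.

\subsection{Tests}

A \emph{token} is an element $(v,i)$ of $V(G)\times\{1,2,3,4\}$. It is \emph{true} if $\varphi(v)=i$. A \emph{pattern} is a set of at most six tokens. A token $(u,i)$ \emph{hits} a pattern if the pattern contains a token $(v,i)$ with $v$ adjacent to $u$. Two patterns are \emph{independent} if no token of one hits the other. A \emph{test} is a non-empty finite sequence $\Sigma$ of patterns, and $f_\Sigma(u,i)$ denotes the fraction of its terms that are hit by $(u,i)$.

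We need the theorem of Vapnik and Chervonenkis \cite{VC}. It states that for every $d$ and $\varepsilon>0$ there is $b$ with the following property. For every finite set system of VC-dimension at most $d$, and every probability distribution on its ground set, there is a sequence of at most $b$ elements in which the frequency of each set differs from its probability by at most $\varepsilon$. We also use the Sauer--Shelah lemma, and the fact that VC-dimension stays bounded under duality and under unions of boundedly many sets; see \cite[Chapter 10]{Mat}.

\begin{lemma}\label{lem:test}
Let $m\ge1$ and $\varepsilon>0$. Let $\cal F$ be a family of patterns, none of which is independent of itself, with no $m$ pairwise independent members. Then there is a set of tests, whose number and lengths are bounded in terms of $r,m,\varepsilon$, such that:
\begin{itemize}
\itemsep=0em
\item[(a)] each test $\Sigma$ satisfies $f_\Sigma\le\varepsilon$ on all true tokens;
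\item[(b)] each member of $\cal F$ contains a token with $f_\Sigma>1/(6m)$ for some test $\Sigma$.
\end{itemize}
\end{lemma}
\begin{proof}
We first show that the neighborhoods of $G$ have bounded VC-dimension. Let $h=6+2r$. If they shatter a very large set, then they shatter a very large stable set $A$. Some color class of $\varphi$ has at least $2^{|A|}/4$ distinct neighborhoods in $A$. By the Sauer--Shelah lemma, it shatters a subset $A'$ of $A$ of size $2h$. Then $A'$ together with this color class contains every bipartite graph on $h$ vertices, including $P_6+rP_2$, a contradiction.

The tokens that hit a given pattern form a union of at most six sets $N(v)\times\{i\}$. So the system of these unions has bounded VC-dimension, and so does its dual.

We use induction on $m$. We may assume that $\cal F$ is not empty, so $m\ge2$. By the minimax theorem, one of the following two cases occurs.

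In the first case there is a distribution on the true tokens under which each member of $\cal F$ is hit with probability at least $\varepsilon/2$. By \cite{VC}, a bounded set of true tokens hits every member. For each token $t$ in this set, take the test whose only term is $\{t\}$. Its function is $0$ on true tokens, and $1$ on some token of each pattern hit by $t$. So (a) and (b) hold.

In the second case there is a distribution on $\cal F$ under which each true token hits a random member with probability at most $\varepsilon/2$. By \cite{VC}, there is a bounded sequence $\Sigma$ of members of $\cal F$ that satisfies (a). Let ${\cal F}'$ consist of the members all of whose tokens have $f_\Sigma\le1/(6m)$. The tokens of any $m-1$ members of ${\cal F}'$ hit at most a fraction $(m-1)/m$ of the terms of $\Sigma$, so some term is independent of all these members. Hence ${\cal F}'$ has no $m-1$ pairwise independent members. We add $\Sigma$ to the tests given by induction for ${\cal F}'$.
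\end{proof}

\subsection{Building a tower}

\noindent{\it Proof of Theorem~\ref{thm:tower}.}
Let $m=r+2$. We use two kinds of families of patterns.
\begin{itemize}
\item For a color $i$, the family ${\cal F}(i)$ consists of the sets $V(P)\times\{i\}$, where $P$ is an induced $P_6$.
\item Let $q$ be a vertex, and let $A_1,A_2,A_3$ be pairwise intersecting sets of at most two colors. The family ${\cal F}(q,A_1,A_2,A_3)$ consists of the sets $(\{u\}\times A_1)\cup(\{v\}\times A_2)\cup(\{w\}\times A_3)$ such that $q$-$u$-$v$-$w$ is an induced path.
\end{itemize}
In each family, any two vertices from any two members occur in tokens with a common color. So no member is independent of itself, and independent members have disjoint and anticomplete vertex sets. Hence ${\cal F}(i)$ has no $m$ pairwise independent members. Nor has a family of the second kind. Indeed, $m$ paths $u_k$-$v_k$-$w_k$ would give the induced path $v_2$-$u_2$-$q$-$u_1$-$v_1$-$w_1$, and the edges $v_kw_k$ with $k\ge3$ would complete a $P_6+rP_2$.

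Let $\theta_k=2^{-k}/(6m)$ and $\varepsilon=\theta_T$. We define sets of tests ${\cal T}_0\subseteq\cdots\subseteq{\cal T}_T$. The set ${\cal T}_0$ consists of the tests given by Lemma~\ref{lem:test} for the four families ${\cal F}(i)$, and one test whose only term is a single true token. To obtain ${\cal T}_{k+1}$, we add to ${\cal T}_k$ the tests given by the lemma for all families ${\cal F}(q,A_1,A_2,A_3)$ such that $q$ occurs in a test of ${\cal T}_k$. Put
\[
L_{T-k}(u)=\{i\mid f_\Sigma(u,i)\le\theta_k\mbox{ for all }\Sigma\in{\cal T}_k\}.
\]
These lists are nested, and $\varphi$ is an $L_0$-coloring. The choice of ${\cal T}_0$ gives (T1) and (T2).

To prove (T3), let $s=T-k-1$ and let $u$-$v$-$w$ be as in (T3). Suppose that some color $j\in L_s(v)\cap L_s(w)$ is not in $L_{s+1}(u)$. Then some $\Sigma\in{\cal T}_k$ satisfies
\[
f_\Sigma(u,j)>\theta_k=2\theta_{k+1}\ge f_\Sigma(v,j)+f_\Sigma(w,j).
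\]
So a term of $\Sigma$ is hit by $(u,j)$ and by neither $(v,j)$ nor $(w,j)$. This term contains a token $(q,j)$ with $q$ adjacent to $u$ and to neither $v$ nor $w$. Thus $q$-$u$-$v$-$w$ is an induced path. Choose a common color for each two of the lists $L_s(u),L_s(v),L_s(w)$. This gives a member of some family ${\cal F}(q,A_1,A_2,A_3)$ all of whose tokens have $f_{\Sigma'}\le\theta_{k+1}$ for all $\Sigma'\in{\cal T}_{k+1}$, contrary to Lemma~\ref{lem:test}(b).

The number and lengths of the tests are bounded in terms of $r$. The algorithm enumerates all sequences ${\cal T}_0\subseteq\cdots\subseteq{\cal T}_T$ within these bounds, and keeps those that define a tower.
\hfill$\Box$

\section{Magnets and wraps}\label{sec:red}

In this section and the next, $G$ is a connected $(P_6+rP_2)$-free graph with a tower, and we assume that $G$ has an $L_0$-coloring. A vertex is \emph{dead} if its $L_0$-list has one color, and \emph{alive} otherwise. Our goal is a $4$-coloring of $G$ that gives each dead vertex its color. It need not be an $L_0$-coloring.

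A vertex $v$ \emph{has} a color, or a set of colors, \emph{at depth $s$} if these colors belong to $L_s(v)$. It is \emph{big} at depth $s$ if $|L_s(v)|\ge3$. The list of a big vertex meets the list of every alive vertex, and this is often why (T3) applies. We describe an application of (T3) by saying that the path $u$-$v$-$w$ \emph{gives} colors to $u$. Each application raises the depth by one.

The first lemma uses the chains of \cite{CKOS}, and the observation that a long chain contains a long induced path or a large clique (see \cite{BC}).

\begin{lemma}\label{lem:close}
Let $s\le T-50$, let $\lambda$ be a set of colors, and let $Y\subseteq V(G)$ consist of vertices whose $L_s$-lists meet $\lambda$. Let $vw$ be an edge of $G[Y]$ whose ends have $\lambda$ at depth $s$. Then $G[Y]$ has a homogeneous set that contains $v,w$ and whose vertices all have $\lambda$ at depth $s+50$.
\end{lemma}
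\begin{proof}
Let $M_0=\{v,w\}$, and obtain $M_{k+1}$ by adding to $M_k$ all vertices of $Y$ that are mixed on it. Each $M_k$ is connected, so each added vertex is mixed on an edge of $M_k$. By (T3) and induction, the vertices of $M_k$ have $\lambda$ at depth $s+k$, for $k\le50$. It suffices to prove that $M_{50}=M_{49}$.

Suppose not. For $k\ge2$, a vertex $u_k\in M_k\setminus M_{k-1}$ is mixed on $M_{k-1}$ and not on $M_{k-2}$. So there is $u_{k-1}\in M_{k-1}\setminus M_{k-2}$ such that either $u_k$ is complete to $M_{k-2}$ and not adjacent to $u_{k-1}$, or $u_k$ is anticomplete to $M_{k-2}$ and adjacent to $u_{k-1}$. Define $u_{50},\ldots,u_1$ in this way. Vertices of the first kind whose indices have the same parity form a clique, so at most eight of the indices $2,\ldots,50$ are of the first kind. Hence five consecutive indices are of the second kind. They yield an induced $P_6$, contrary to (T2).
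\end{proof}

\subsection{Reduction rules}

Let $W$ be the set of alive vertices. From now on, vertices, neighbors and paths are taken in $G[W]$, unless we mention dead vertices or $V(G)$ explicitly. An edge is \emph{tight} if the $L_0$-lists of its ends intersect. A \emph{zone} is a component of the graph on $W$ formed by the tight edges.

The following rules shrink $L_0$ and preserve the existence of an $L_0$-coloring. We apply a rule only when the earlier ones have no effect.
\begin{itemize}
\item[(R1)] Remove the color of each dead vertex from the lists of its neighbors. If two adjacent vertices have the same pair as their list, remove this pair from the lists of their common neighbors.
\item[(R2)] If a vertex has a color that none of its neighbors has, reduce its list to that color.
\item[(R3)] If one of the procedures (i)--(iv) below finds an $L_0$-coloring of a zone, or of a component of $G[W]$, reduce the lists of its vertices to the colors found.
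\end{itemize}

(i) Look for an $L_0$-coloring of a zone with at most three colors.

\smallskip
(ii) If a zone splits into two non-empty sets complete to each other, try all ways of dividing the colors between the two sets. Each set receives at most three colors.

\smallskip
(iii) A \emph{magnet} for a zone $\Gamma$ is a set $F$ of at most eight vertices such that every vertex of $\Gamma\setminus F$ that is big at depth $0$ has two adjacent neighbors in $F$. If $\Gamma$ has a magnet, try all $4$-colorings of $F$. Each leaves lists of size at most two on $\Gamma$.

\smallskip
(iv) Let $K$ be a component of $G[W]$ with connected complement. Suppose that the graph obtained by picking one vertex from each module of $K$ is $P_6$-free. Suppose also that for some color, say $4$, no edge between two modules has color $4$ at both ends at depth $0$.

For each module $Q$, compute the family ${\cal S}(Q)$ of sets $S\subseteq123$ such that $Q$ has an $L_0$-coloring with at most three colors, all in $S\cup\{4\}$. Replace $Q$ by a stable set that has one vertex with list $A$ for each set $A\subseteq123$ that meets every member of ${\cal S}(Q)$. Since ${\cal S}(Q)$ is closed under supersets, this stable set can be colored from $S$ if and only if $S\in{\cal S}(Q)$. Some vertex is complete to $Q$, so every $4$-coloring of $K$ uses at most three colors on $Q$. Hence colorings of the new graph from its lists give $L_0$-colorings of $K$, and conversely. The new graph is $P_6$-free and its lists lie in $123$, so it can be colored in polynomial time.

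\smallskip
Since $G$ has an $L_0$-coloring, each of (ii)--(iv) succeeds whenever its hypothesis holds.

\medskip

The last rule concerns the following situation. A vertex $c$ is \emph{wrapped} if it is big at depth $0$ and there is a color $\mu\notin L_6(c)$ such that some neighbor of $c$ has $\mu$ at depth $0$, and every such neighbor has only two colors at depth $6$. We take $\mu=4$ in the notation. Let $A$ be the set of neighbors of $c$ that have color $4$ at depth $0$, and let $A_i$ consist of those with list $\{i,4\}$. Let $Z$ be the component containing $c$ of the graph induced by the vertices that lack color $4$ at depth $0$. We call $(Z,A)$ the \emph{wrap} of $c$.

\begin{lemma}\label{lem:wrap}
If (R1) and (R2) have no effect, then every wrap $(Z,A)$ has the following properties.
\begin{itemize}
\itemsep=0em
\item[(a)] The sets $A_1,A_2,A_3$ are stable and pairwise complete, and at least two of them are non-empty. No vertex of $N(A)$ has color $4$ at depth $0$.
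\item[(b)] Let $z\in Z$ and $v\notin Z$ have intersecting $L_0$-lists. Then $z$ is adjacent to $v$ if and only if $v\in A$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) If $a\in A$ has a neighbor $w\notin A$ with color $4$, the path $c$-$a$-$w$ gives $4$ to $c$, which is impossible. If $a\in A_i$ and $a'\in A_j$ are non-adjacent and $i\ne j$, the path $a$-$c$-$a'$ gives a third color to $a$. Each $A_i$ is stable by (R1), and $A$ contains an edge by (R2).

(b) The statement is clear for $z=c$. Otherwise let $c=z_0,z_1,\ldots,z_k=z$ be a shortest path in $Z$, and choose a pair $\pi\subseteq L_0(z_1)$. The lists on this path pairwise intersect. By (T3), $z_j$ has $\pi$ at depth $j-1$ for $j\ge1$. So $k\le4$ by (T2), and the whole path has $\pi$ at depth $3$.

By (a), some $a\in A$ has a color $i\in\pi$. Every such $a$ is complete to the path, for otherwise some path $a$-$z_{j-1}$-$z_j$ gives $\pi$ to $a$ at depth $4$. Let $a'\in A$ have a list that misses $\pi$ and meets $L_0(z)$. Then $a'$ is adjacent to $a$. It is also adjacent to $z$, for otherwise $a'$-$a$-$z$ gives $i$ to $a'$. This proves the ``if'' part.

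Now suppose that $v\notin A$ is adjacent to $z$. Since $v\notin Z$, it has color $4$, so it is anticomplete to $A\cup\{c\}$. The path $v$-$z$-$a$ gives $i$ to $v$ at depth $4$. Let $j\ge1$ be minimum with $v$ adjacent to $z_j$. The path $v$-$z_j$-$z_{j-1}$ gives $\pi$ to $v$ at depth $5$. Then $a$-$z_j$-$v$ gives $\pi$ to $a$ at depth $6$, a contradiction.
\end{proof}

If a vertex of $A_i$ is colored $4$, then every other set $A_j$ is colored $j$. So Lemma~\ref{lem:wrap} justifies the following rule.
\begin{itemize}
\item[(R4)] Let $(Z,A)$ be a wrap with $A_i\ne\emptyset$. If $Z$ has no $L_0$-coloring that avoids all colors $j\ne i$ with $A_j\ne\emptyset$, remove color $4$ from the lists of $A_i$.
\end{itemize}
The rules can be applied exhaustively in polynomial time. From now on we assume that none of them has any effect.

\subsection{The structure of a reduced tower}

\begin{lemma}\label{lem:mod}
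\begin{itemize}
\itemsep=0em
\item[(a)] No zone is contained in the union of two non-empty sets that are complete to each other. In particular every component of $G[W]$ is partitioned by its modules.
\item[(b)] Two adjacent vertices in different modules have at most two common colors at depth $500$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) If a zone meets both sets, procedure (ii) colors it. If it lies in one of them, every $L_0$-coloring of $G$ uses at most three colors on it, and (i) colors it. So the components of $G[W]$ have connected complements. They have at least two vertices by (R2).

(b) Suppose that an edge between two modules of a component $K$ has $123$ at both ends at depth $500$. The only homogeneous set of $K$ that contains this edge is $K$. By Lemma~\ref{lem:close}, all vertices of $K$ have $123$ at depth $550$, and so $K$ is $P_6$-free.

Since (iv) does not apply, some edge between two modules of $K$ has color $4$ at both ends at depth $0$. Apply Lemma~\ref{lem:close} to this edge with $s=550$, $\lambda=1234$ and $Y=V(G)$. We get a homogeneous set of $G$ whose vertices have all four colors at depth $T$. This set contains $K$, because its intersection with $K$ is homogeneous in $K$. By (T1) it is not $V(G)$. As $G$ is connected, some vertex of $V(G)$ is complete to $K$. Hence (i) colors the zones in $K$, a contradiction.
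\end{proof}

From now on, a \emph{module} means a module of a component of $G[W]$.

\begin{lemma}\label{lem:two}
Let $d\le210$, and let $c$ be big at depth $d$. Then one of the following holds.
\begin{itemize}
\itemsep=0em
\item[(a)] There is a color $\mu\notin L_{d+6}(c)$ such that some neighbor of $c$ has $\mu$ at depth $0$, and every such neighbor has only two colors at depth $d+6$.
\item[(b)] There is a pair $\pi\subseteq L_{d+200}(c)$ such that every neighbor of $c$ whose $L_d$-list meets $\pi$ has $\pi$ at depth $d+200$.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose that neither holds. We will find a magnet for the zone of $c$.

Since (b) fails, for each pair $\pi\subseteq L_{d+200}(c)$ there is a neighbor $t_\pi$ of $c$ that has exactly one color of $\pi$ at every depth from $d$ to $d+200$. If $L_{d+6}(c)$ misses a color $\mu$, and some neighbor of $c$ has $\mu$ at depth $0$, then, since (a) fails, we can choose such a neighbor $c'$ that is big at depth $d+6$. Let $F$ consist of $c$, the vertices $t_\pi$, and $c'$ if it is defined. Thus $|F|\le8$.

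The list of an alive vertex grows at most twice. So there is $s$ with $d+6\le s\le d+190$ such that the lists of all vertices of $F$ are constant from depth $s$ to depth $s+10$. Write $L^k=L_{s+k}$, and let $\Lambda=L^0(c)$. Say that $w$ is \emph{$k$-attached through $u$} if $w\notin N[c]$, the vertex $u$ is a common neighbor of $w$ and $c$, and $L^k(w)$ meets $L^k(u)$.
\begin{equation}\label{m1}
\longbox{Let $k\le8$, let $u\in N(c)$, and let $\pi\subseteq L^k(u)\cap\Lambda$ be a pair. Then $u$ is adjacent to $t_\pi$. If $w$ is $k$-attached through $u$, then $\pi\subseteq L^{k+1}(w)$ and $w$ is adjacent to $t_\pi$.}
\end{equation}
Proof: If $u$ is not adjacent to $t_\pi$, the path $t_\pi$-$c$-$u$ gives $\pi$ to $t_\pi$. The path $w$-$u$-$c$ gives $\pi$ to $w$. If $w$ is not adjacent to $t_\pi$, the path $t_\pi$-$u$-$w$ then gives $\pi$ to $t_\pi$. This proves (\ref{m1}).
\begin{equation}\label{m2}
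\longbox{Let $k\le8$, and let $w$ be $k$-attached through a vertex $u$ with $|L^{k+1}(u)\cap\Lambda|=1$. Then $c'$ is defined and is adjacent to $u$ and $w$.}
\end{equation}
Proof: Here $\Lambda$ misses a color $\mu$, and $u$ has the same list $\{i,\mu\}$ at all depths up to $s+k+1$. So $c'$ is defined. If $u$ is not adjacent to $c'$, the path $u$-$c$-$c'$ gives $u$ two colors of $\Lambda$. If $w$ is not adjacent to $c'$, then $w$-$u$-$c'$ gives $\mu$ to $w$, and then $c$-$u$-$w$ gives $\mu$ to $c$. This proves (\ref{m2}).
\begin{equation}\label{m3}
\longbox{Let $w$ be $k$-attached, with $k\le4$. Then there are $u\in N(c)$ and a pair $\pi\subseteq\Lambda\cap L^{k+1}(u)\cap L^{k+2}(w)$ such that $w$ is adjacent to $u$ and $t_\pi$. Moreover $w$ has two adjacent neighbors in $F$, and $w$ is $0$-attached.}
\end{equation}
Proof: By (\ref{m2}), $w$ is $(k+1)$-attached through a vertex $u$, possibly $c'$, with two colors of $\Lambda$ in $L^{k+1}(u)$. So (\ref{m1}) gives the first statement. Now $w$ is $(k+2)$-attached through $t_\pi$. If $t_\pi$ has a pair $\sigma\subseteq\Lambda$, then $t_\sigma$ is adjacent to $t_\pi$ and $w$, by (\ref{m1}). Otherwise $c'$ is adjacent to both, by (\ref{m2}). In either case $w$ has two adjacent neighbors in $F\setminus\{c\}$ with different lists. These lists are constant and together contain at least three colors, so one of them meets $L^0(w)$. This proves (\ref{m3}).
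\begin{equation}\label{m4}
\longbox{If $w$ is $0$-attached, $ww'$ is a tight edge and $w'\notin N[c]$, then $w'$ is $0$-attached.}
\end{equation}
Proof: Suppose not. By (\ref{m3}), $w'$ is not $4$-attached. Take $u$ and $\pi$ as in (\ref{m3}) for $w$, with $k=0$. We claim that $L^3(w')$ meets $\pi$. Otherwise $w'$ has list $\bar\pi$, which meets the list of $t_\pi$. So $w'$ is not adjacent to $t_\pi$, and $w'$-$w$-$t_\pi$ gives $w'$ a color of $\pi$ in $L^3$. The claim follows. Hence $w'$ is not adjacent to $u$, and $w'$-$w$-$u$ gives $\pi\subseteq L^4(w')$. Therefore $w'$ is not adjacent to $t_\pi$, and $t_\pi$-$w$-$w'$ gives $\pi$ to $t_\pi$, a contradiction. This proves (\ref{m4}).

\medskip

By (\ref{m4}), every vertex in the zone of $c$ is in $N[c]$ or is $0$-attached. A big neighbor of $c$ is adjacent to $c$ and some $t_\pi$, by (\ref{m1}). A $0$-attached vertex has two adjacent neighbors in $F$, by (\ref{m3}). So $F$ is a magnet, and (R3) applies, a contradiction.
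\end{proof}

\section{When there are free sides}\label{sec:free}

For a pair $\pi$, a \emph{$\pi$-side} is a component of the graph induced by the alive vertices whose $L_0$-lists meet $\pi$. Every neighbor of a $\pi$-side has $L_0$-list $\bar\pi$. A $\pi$-side is \emph{free} if it is not contained in a module and all its vertices have $\pi$ at depth $210$. On free sides we will give back to the vertices the colors that they have lost.

\begin{lemma}\label{lem:bfs}
Let $c$ be a vertex of a $\pi$-side $C$, and let $s\le207$. If $c$ and all its neighbors in $C$ have $\pi$ at depth $s$, then all vertices of $C$ have $\pi$ at depth $s+3$.
\end{lemma}
\begin{proof}
By (T3) and induction, a vertex at distance $j\ge1$ from $c$ in $C$ has $\pi$ at depth $s+j-1$. By (T2), no vertex is at distance $5$.
\end{proof}

\begin{lemma}\label{lem:big}
Let $c$ be big at depth $0$ and lie in no free side. Then $c$ is wrapped, and no vertex of its wrap lies in a free side.
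\end{lemma}
\begin{proof}
Suppose that $c$ is not wrapped. By Lemma~\ref{lem:two} with $d=0$ and Lemma~\ref{lem:bfs}, for some pair $\pi$, say $12$, the $\pi$-side $C$ of $c$ has $\pi$ at depth $203$. As $C$ is not free, it is contained in a module $M$. So all vertices of $N(M)$ have $L_0$-list $34$. By Lemma~\ref{lem:mod}(a), there is a tight edge $bw$ with $b\in N(M)$ and $w\notin N[M]$.

We claim that for each $j\in\{3,4\}$, some vertex $y_j\in M$ is big and has color $j$ at depth $203$. We may assume that $3\in L_0(c)$, so we can take $y_3=c$. If $4\in L_1(c)$, take $y_4=c$. Otherwise, by (R2), $b$ has a neighbor $b'\ne c$ with color $4$ at depth $0$. It is adjacent to $c$, for otherwise $c$-$b$-$b'$ gives $4$ to $c$. By (R1) its list is not $34$. So $b'\in C$, and we take $y_4=b'$.

The paths $w$-$b$-$y_j$ give $34$ to $w$ at depth $204$. For every $y\in M$ whose $L_0$-list meets $34$, the path $y$-$b$-$w$ then gives $34$ to $y$. By Lemma~\ref{lem:bfs}, the $34$-side of $c$ has $34$ at depth $208$. It contains $b$, so it is free, a contradiction.

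So $c$ has a wrap $(Z,A)$, with missing color $4$ say. Suppose that a $\sigma$-side $C$ meets $Z\cup A$. We show that $c\in C$, so that $C$ is not free. If $C$ meets $A$, this holds because $c$ is big and complete to $A$. Otherwise $C$ meets $Z$. By Lemma~\ref{lem:wrap}, every vertex of $Z$ has a neighbor in $A$, and so $4\notin\sigma$. Then every $L_0$-list in $Z$ meets $\sigma$, and $Z\subseteq C$.
\end{proof}

\begin{lemma}\label{lem:cross}
If $\sigma$ and $\sigma'$ cross, then a free $\sigma$-side $C$ and a free $\sigma'$-side $C'$ are disjoint and anticomplete.
\end{lemma}
\begin{proof}
Let $\sigma=12$ and $\sigma'=13$. We use the following observation. Suppose that $v$ has two neighbors outside its module that share crossing pairs with $v$ at depth $210$. By Lemma~\ref{lem:mod}(b), they share no further color with $v$ at depth $410$. Every pair crosses one of two crossing pairs. So outcome (b) of Lemma~\ref{lem:two} fails for $v$ with $d=210$.

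Suppose that $v\in C\cap C'$. Then $v$ has $123$ at depth $210$. Neither side lies in the module of $v$, so $v$ has a neighbor in $C$ and a neighbor in $C'$ outside its module. Hence outcome (b) fails for $v$. Every neighbor of $v$ lies in $C\cup C'$, so those that have color $4$ are big at depth $210$. Hence outcome (a) fails too, a contradiction.

So $C$ and $C'$ are disjoint. Suppose that $u\in C$ is adjacent to $u'\in C'$. Then $L_0(u)=24$ and $L_0(u')=34$, so at depth $210$ these vertices have $124$ and $134$ respectively. Let $x\in C$ be a neighbor of $u$ outside the module of $u$. If $u'$ is in that module, then $x$ is adjacent to $u'$. So $L_0(x)=24$, and $x$ shares $124$ with $u$, contrary to Lemma~\ref{lem:mod}(b). Hence $u'$ is outside the module. Now $x$ and $u'$ share the crossing pairs $12$ and $14$ with $u$, so outcome (b) fails for $u$. Outcome (a) fails because $u'$ has color $3$ at depth $0$ and is big at depth $210$. This is a contradiction.
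\end{proof}

Define $L^*$ from $L_0$ as follows. For each free $\pi$-side and each of its vertices $v$, add to the list of $v$ those colors of $\pi$ that are not the color of a dead neighbor of $v$. By Lemma~\ref{lem:cross}, we have:
\begin{itemize}
\item[($*$)] If $u$ lies in a free $\pi$-side $C$, and a neighbor $v$ of $u$ has $L^*(v)\cap\pi\ne\emptyset$, then $v\in C$.
\end{itemize}
We will find an $L^*$-coloring of $G$. The $L^*$-list of an alive vertex never contains the color of a dead neighbor, so it suffices to color $G[W]$.

\subsection{Clusters}

Let $C$ be a free $\pi$-side. A vertex of $C$ is \emph{decided} if its $L_0$-list is $\pi$, and \emph{undecided} otherwise. Undecided vertices are big at depth $210$. A vertex with $L_0$-list $\bar\pi$ is \emph{opposite}. A module is \emph{active} if it contains an undecided vertex of $C$.

Let $\cal M$ be a component of the adjacency graph of the active modules, and let $U$ be the set of undecided vertices of $C$ in the members of $\cal M$.
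\begin{itemize}
\item Suppose that $|{\cal M}|\ge2$. Let $B$ be the set of opposite vertices with a neighbor in $U$. The \emph{blocks} are the sets $M\cap C$ with $M\in\cal M$.
\item Suppose that ${\cal M}=\{M\}$. Then $N(M)$ consists of decided vertices of $C$, of which there is at least one, and a set $B$ of opposite vertices. If $B\ne\emptyset$, then $B\cup U$ lies in one $\bar\pi$-side. We call $M$ \emph{plain} if $B\ne\emptyset$ and either this side is free or no vertex of $U$ has $\bar\pi$ at depth $0$. In that case the vertices of $U$ are called \emph{simple}. If $M$ is not plain, then $M$ is the only block.
\end{itemize}
Except in the plain case, the union of $B$ and the blocks is a \emph{cluster} of $C$. Each vertex of a cluster is in $C$ or is opposite.

\begin{lemma}\label{lem:cluster}
Distinct clusters are disjoint. Every cluster $D$ of $C$ has the following properties, where colors are taken at depth $0$.
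\begin{itemize}
\itemsep=0em
\item[(a)] The set $B$ is stable, and is complete to all vertices of the blocks that have a color of $\bar\pi$.
\item[(b)] If the ends of an edge share a color of $\bar\pi$ and one end is in $D$, then both are in $D$, and they are not in two different blocks.
\item[(c)] The cluster $D$ meets no free side other than $C$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\pi=12$. If $B$ is complete to $U$, then it is stable by (R1). Each vertex of $D$ is in $C$ or has a neighbor in $C$. So by Lemma~\ref{lem:cross}, for (c) we need only consider $34$-sides.

\medskip
{\it Case 1: $|{\cal M}|\ge2$.} By Lemma~\ref{lem:mod}(b), whenever $u,u'\in U$ are adjacent and in different modules, one has list $123$ and the other has list $124$ at all depths from $210$ to $500$. Such edges form a connected graph on $U$. Let $uu'$ be one of them, with $u$ having $123$.

If $b\in B$ is adjacent to $u$ and not to $u'$, the path $u'$-$u$-$b$ gives $3$ to $u'$, which is impossible. The same holds with $u,u'$ exchanged. By connectivity, $B$ is complete to $U$, and (a) follows.

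By definition, a neighbor of $U$ that has color $3$ or $4$ is in $B$. Let $b\in B$ have a neighbor $w$ with color $4$. Then $w$ is adjacent to $u$, for otherwise $u$-$b$-$w$ gives $4$ to $u$. So $w\in U\cup B$. The same argument with $u'$ handles color $3$. Adjacent vertices in different blocks share neither $3$ nor $4$. So (b) holds.

A $34$-side that meets $D$ contains a vertex of $U$, and this vertex lacks $3$ or $4$ at depth $210$. So (c) holds.

\medskip
{\it Case 2: ${\cal M}=\{M\}$.} Here (a) is clear. If $B=\emptyset$, then (b) holds, and every $34$-side that meets $M$ lies in $M$, so (c) holds.

Suppose that $B\ne\emptyset$. Only one $34$-side $C'$ meets $D$. As $M$ is not plain, $C'$ is not free, which proves (c), and some $z\in U$ has $34$ at depth $0$. Thus $z$ is big at depth $0$. If (b) fails, then some $b\in B$ has a neighbor $w\in C'\setminus N[M]$. The path $w$-$b$-$z$ gives $34$ to $w$. For each $y\in M\cap C'$, the path $y$-$b$-$w$ then gives $34$ to $y$ at depth $2$. By Lemma~\ref{lem:bfs} applied to $z$, the side $C'$ is free, a contradiction.

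\medskip
Finally, let $v$ belong to a cluster $D$ of $C$ and a cluster $D'$ of $C'$. If $D\cap D'$ meets $C\cup C'$, then $C=C'$ by (c), and $D=D'$ because their blocks meet a common module. So suppose that $v$ is opposite for both sides, which therefore have the same pair. If $v$ is in the set $B$ of $D$, it has an undecided neighbor in $D$, and this neighbor lies in $D'$ by (b). The case of $D'$ is symmetric. Otherwise the module of $v$ is a block of both clusters. In each case $D\cap D'$ meets $C\cup C'$ after all.
\end{proof}

\subsection{The algorithm}

A simple vertex of a free $\pi$-side lies in no cluster, by Lemma~\ref{lem:cluster}(c). Either it is also a simple vertex of a free $\bar\pi$-side, or its $L^*$-list has exactly one color of $\bar\pi$. A vertex that lies in no free side and no cluster is \emph{ordinary} if its $L_0$-list has two colors, and \emph{postponed} otherwise.

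\begin{theorem}\label{thm:solve}
An $L^*$-coloring of $G$ exists and can be found in polynomial time.
\end{theorem}
\begin{proof}
We define an instance of $2$-satisfiability with the following two-valued variables.
\begin{itemize}
\itemsep=0em
\item Each cluster of a $\pi$-side has a variable. Its value is a color of $\bar\pi$, to be given to all vertices of $B$.
\item Each simple vertex has one variable. Its value, $\pi$ or $\bar\pi$, is the pair from which the color of the vertex will be taken.
\item Each ordinary vertex has a variable, whose value is its color.
\end{itemize}

The \emph{nodes} of a free $\pi$-side $C$ are its blocks and its vertices outside the blocks. Two nodes are \emph{adjacent} if there is an edge between their vertices in $C$, and then all such edges are present. A block \emph{depends} on the variable of its cluster, and a simple vertex depends on its own variable. The other nodes are decided vertices and depend on no variable.

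Given the values of the variables, we say when a set $\Lambda\subseteq\pi$ is \emph{admissible} for a node.
\begin{itemize}
\itemsep=0em
\item For a simple vertex with value $\bar\pi$, every $\Lambda$ is admissible.
\item For any other single vertex $v$, the set $\Lambda$ must meet $L^*(v)$.
\item For a block, let $S$ be $\bar\pi$ minus the color given to $B$, or $S=\bar\pi$ if $B=\emptyset$. The block must have an $L^*$-coloring with at most three colors, all in $\Lambda\cup S$.
\end{itemize}
A \emph{solution} for a set of nodes chooses an admissible set for each node so that adjacent nodes get disjoint sets.

A node is \emph{present} if $\emptyset$ is not admissible for it, and \emph{double} if $\pi$ is its only admissible set. The \emph{list} of a present node consists of the colors $i$ such that $\{i\}$ is admissible. Supersets of admissible sets are admissible. So a solution exists if and only if every node has an admissible set, no double node has a present neighbor, and the remaining present nodes can be colored from their lists. This can be decided, and a solution found, in polynomial time.

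Call a color \emph{internal} for an edge if an end of the edge lies in a free side whose pair contains that color. We impose the following constraints.
\begin{itemize}
\item[(C1)] Adjacent simple vertices of the same free side have different values.
\item[(C2)] For each free side and each set of at most two variables, the nodes that depend on these variables, together with those that depend on none, have a solution.
\item[(C3)] If the ends of an edge are simple or ordinary, they do not both take a color $j$ that is not internal for the edge.
\end{itemize}
In (C3), a simple vertex that can take $j$ has no other color outside the pair of its side, so its variable determines whether it takes $j$. Thus every constraint involves at most two variables. We observe that:
\begin{equation}\label{sat}
\mbox{The constraints are satisfiable.}
\end{equation}
Proof: Let $\varphi$ be an $L_0$-coloring. Set the variables of simple and ordinary vertices according to $\varphi$. For each cluster with $B\ne\emptyset$, choose a color that $\varphi$ uses on $B$. Then (C3) holds. Adjacent simple vertices lie in the same plain module, which is complete to a vertex with list $\pi$ and to a vertex with list $\bar\pi$. So (C1) holds. By Lemma~\ref{lem:cluster}(a), the blocks avoid the color chosen for $B$. Each block uses at most three colors, since some vertex is complete to it. So the sets $\varphi(Q)\cap\pi$, over all nodes $Q$ of a side, form a solution, and (C2) holds. This proves (\ref{sat}).

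\medskip
We compute a satisfying assignment and keep it fixed.
\begin{equation}\label{short}
\mbox{For every free side $C$, the set of all its nodes has a solution.}
\end{equation}
Proof: Let $\pi=12$, and suppose that there is no solution. Then the present nodes contain one of the following obstructions:
\begin{itemize}
\itemsep=0em
\item a node with no admissible set;
\item a double node and one of its neighbors;
\item an induced odd cycle;
\item an induced path that cannot be colored, whose ends have one-element lists and whose interior nodes have list $12$.
\end{itemize}
Picking one vertex of $C$ from each node gives an isomorphic induced subgraph of $G$. By (T2), the cycle or path has at most five nodes.

Suppose that it is a path $Q_1$-$\cdots$-$Q_5$. Its ends have different lists, say $\{1\}$ for $Q_1$ and $\{2\}$ for $Q_5$. Some vertex $v_1\in Q_1\cap C$ has a dead neighbor $q$ of color $2$. For otherwise every vertex of $Q_1\cap C$ has $2$ in its $L^*$-list, and replacing color $1$ by $2$ shows that $\{2\}$ is admissible for $Q_1$. For $2\le k\le5$, the set $\{2\}$ is admissible for $Q_k$ and $\emptyset$ is not, so some $v_k\in Q_k\cap C$ has $2\in L^*(v_k)$. This vertex is not adjacent to $q$. Then $q$-$v_1$-$\cdots$-$v_5$ is an induced $P_6$ whose vertices all have color $2$ at depth $T$, contrary to (T2).

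Hence the obstruction has no three pairwise non-adjacent nodes. But present nodes that depend on different variables are non-adjacent, by (C1) and the definition of clusters. So the obstruction involves at most two variables, contrary to (C2). This proves (\ref{short}).

\medskip
Take a solution for each free side, and color its nodes accordingly. Color the sets $B$ and the ordinary vertices as their variables prescribe. If a simple vertex has as its value a pair for which it lies in no free side, give it its unique color in that pair. All vertices except the postponed ones are now colored from $L^*$.

Suppose that both ends of an edge have color $j$. If $j$ is internal, then by ($*$) both ends lie in the same free side, whose pair contains $j$. This contradicts the definition of a solution. So $j$ is not internal, and it belongs to both $L_0$-lists. If one end is in a cluster, then Lemma~\ref{lem:cluster}(b) puts both ends in that cluster, and not in different blocks. This is impossible, because each block is properly colored, $B$ is stable, and the blocks avoid the color of $B$. Otherwise both ends are simple or ordinary, contrary to (C3). So the coloring is proper.

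It remains to color the postponed vertices, which we do one at a time. Let $c$ be one that is still uncolored. By Lemma~\ref{lem:big}, it has a wrap $(Z,A)$, with missing color $4$ say, that meets no free side. So $L^*=L_0$ on $Z\cup A$. By ($*$) and Lemma~\ref{lem:wrap}, no vertex of $N(A)$ has $4$ in its $L^*$-list, and a vertex of $Z$ shares $L^*$-colors only with its neighbors in $Z\cup A$.

All vertices of $A$ are already colored. Choose a non-empty set $A_i$ that contains all those colored $4$, and recolor all of $A_i$ with $4$. Every other set $A_j$ is colored $j$. Since (R4) has no effect, $Z$ has an $L_0$-coloring that avoids these colors $j$. We use it to color or recolor all of $Z$. The partial coloring remains proper, and $c$ is now colored.
\end{proof}

\noindent{\it Proof of Theorem~\ref{thm:main}.}
We may assume that $G$ is connected and has at least two vertices. Compute the towers of Theorem~\ref{thm:tower}. In each of them, intersect the $L_0$-list of every precolored vertex with its prescribed color. Then apply rules (R1)--(R4) and the algorithm of Theorem~\ref{thm:solve}, abandoning the tower if some step fails. Finally, check whether the result is a $4$-coloring that extends the precoloring.

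If an extension exists, it is an $L_0$-coloring for one of the towers. For that tower every step succeeds. The precolored vertices are dead from the start, so they receive their prescribed colors. There are polynomially many towers, and each is processed in polynomial time.
\hfill$\Box$

\section{The hard cases}\label{sec:hard}

\noindent{\it Proof of Theorem~\ref{thm:hard}.}\setcounter{equation}{0}
The problem is in NP. From an instance of $3$-satisfiability we build two graphs $G_1$ and $G_2$. Colors and subscripts of the sets $V_i$ are taken modulo $4$.

Each graph consists of a clique $\{p_1,p_2,p_3,p_4\}$ and sets $V_1,V_2,V_3,V_4,C$. Vertices of $V_i$ have list $\{i,i+1\}$, and vertices of $C$ have list $123$. We join $p_i$ to every vertex whose list lacks $i$. So, after renaming colors, a $4$-coloring is a coloring from these lists. We make $V_i$ complete to $V_{i+2}$, which imposes no constraint.

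A vertex of $V_i$ is \emph{on} if it has color $i+1$, and \emph{off} if it has color $i$. A \emph{wire} from $u\in V_i$ to $v\in V_j$ is a path $u=u_0,\ldots,u_k=v$ with $4\le k\le7$ and $k\equiv j-i\pmod 4$, whose interior vertices are new and satisfy $u_h\in V_{i+h}$. A coloring of $u$ and $v$ extends to the wire unless $u$ is on and $v$ is off.

For each variable $x$, add two adjacent vertices $v_x,v_{\neg x}\in V_2$. Exactly one of them is on, and we regard its literal as true. For each clause $\ell_1\vee\ell_2\vee\ell_3$, add a vertex $c\in C$ adjacent to three new vertices $t_1,t_2,t_3$, placed as follows:
\begin{itemize}
\itemsep=0em
\item in $G_1$, we put $t_1\in V_4$, $t_2\in V_1$ and $t_3\in V_2$;
\item in $G_2$, we put $t_1,t_2\in V_1$ and $t_3\in V_3$.
\end{itemize}
The list of $t_j$ contains $j$. If color $j$ means on for $t_j$, add a wire from $v_{\neg\ell_j}$ to $t_j$. Otherwise add a wire from $t_j$ to $v_{\ell_j}$.

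Thus $t_j$ is forced to take color $j$ when $\ell_j$ is false, and it can take either of its colors when $\ell_j$ is true. It follows that $c$ can be colored if and only if the clause is satisfied. So each graph is $4$-colorable if and only if the instance is satisfiable. The construction also gives:
\begin{equation}\label{h1}
\longbox{The components of $V_3\cup V_4$ have at most two vertices. Those of $V_i\cup C$ have at most two vertices in $G_1$, and at most three in $G_2$. Each set $V_i\cup V_{i+1}\cup C$ induces a $P_5$-free graph.}
\end{equation}
For the last statement, note that a component of this set lies in a single edge of a wire, or is an edge $v_xv_{\neg x}$ with pendant vertices, or consists of a vertex of $C$ and at most three other vertices.

Let $Q$ be an induced path on at least five vertices, and let $R$ be the set of vertices outside $N[Q]$. We claim that:
\begin{equation}\label{h2}
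\longbox{Either $R$ lies in $V_3\cup V_4$ or in some $V_i\cup C$; or $Q$ has exactly five vertices, and for some $i$ we have $Q\subseteq V_i\cup V_{i+2}\cup C$ and $R\subseteq V_{i+1}\cup V_{i+3}\cup C$.}
\end{equation}
Proof: If $p_4\in Q$, then $R\subseteq V_3\cup V_4$. If $p_i\in Q$ with $i\ne4$, then $R\subseteq V_{i-1}\cup V_i\cup C$. Moreover every neighbor of $p_i$ is complete to $V_{i-1}$ or to $V_i$, so the first outcome holds.

Suppose that $Q$ avoids the clique. By (\ref{h1}), $Q$ meets both $V_i$ and $V_{i+2}$ for some $i$, and so $R\subseteq V_{i+1}\cup V_{i+3}\cup C$. If $Q$ meets $V_{i+1}\cup V_{i+3}$, the first outcome holds. Otherwise $Q\subseteq V_i\cup V_{i+2}\cup C$. As $V_i$ is complete to $V_{i+2}$, the vertices of $Q$ outside $C$ form a subpath on at most three vertices. As $C$ is stable, $Q$ has at most five vertices. This proves (\ref{h2}).

\medskip
Consider $G_1$. In the first outcome of (\ref{h2}), $R$ contains no $P_3$, by (\ref{h1}). So $G_1$ is $(P_6+P_3)$-free. In the second outcome, every $P_3$ in $R$ meets both $V_{i+1}$ and $V_{i+3}$, by (\ref{h1}). The vertices of $R$ anticomplete to such a $P_3$ then lie in the stable set $C$. So $G_1$ is $(P_5+P_3+P_2)$-free.

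Consider $G_2$. In the first outcome, $R$ contains no $P_4$. The set $V_2\cup V_4\cup C$ induces a $P_4$-free graph, because $C$ is stable and anticomplete to $V_2\cup V_4$, and $V_2,V_4$ are complete to each other and induce graphs of maximum degree at most one. So in the second outcome $i$ is odd, and again $R$ contains no $P_4$. Hence $G_2$ is $(P_5+P_4)$-free.
\hfill$\Box$

\section{Concluding remarks}

The algorithm of Theorem~\ref{thm:main} is of theoretical interest only, since the enumeration of tests makes its exponent enormous. It does not extend to arbitrary lists unless $\mathrm{P}=\mathrm{NP}$, because list $4$-coloring is NP-complete for $P_6$-free graphs \cite{GPS}. In our proof the difference appears in the passage from $L_0$ to $L^*$.

We have not completed the classification for all graphs $H$. Together with the results quoted in the introduction, Theorems~\ref{thm:main} and~\ref{thm:hard} determine the complexity of $4$-coloring $H$-free graphs unless $H$ is contained in $rP_4$ or in $P_5+P_3+rP_1$ for some $r$. Our construction of towers does not apply to these two families, because the tree formed by many paths $q$-$u$-$v$-$w$ with a common end $q$ is $2P_4$-free and $(P_5+P_3)$-free. We expect both families to be polynomial.

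\end{document}
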